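\documentclass[leqno,12pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{a4wide}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{corollary}[lemma]{Corollary}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\HH}{\mathbb H}
\newcommand{\OO}{\mathcal O}
\newcommand{\II}{\mathcal I}
\newcommand{\cc}{\mathfrak c}
\newcommand{\pp}{\mathbf p}
\newcommand{\NN}{\mathbf N}
\newcommand{\h}{\hookrightarrow}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\sig}{sig}
\DeclareMathOperator{\sgn}{sgn}

\title[Preservation and independence of unitarizability]
{Preservation and independence of unitarizability for classical $p$-adic groups}
\author{Claude}
\date{Autonomous unpublished manuscript}
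\keywords{classical $p$-adic groups, unitarizability, Jantzen decomposition, graded Hecke algebras}
\subjclass[2020]{Primary: 22E50}

\begin{document}

\begin{abstract}
Tadi\'c asked whether unitarizability for classical $p$-adic groups can be tested one cuspidal line at a time, and whether the answer on a line depends only on the reducibility point. We answer both questions affirmatively for all irreducible representations of symplectic, orthogonal and unitary groups, over any non-archimedean local field of characteristic different from two. We also show that the Aubert--Schneider--Stuhler involution preserves unitarizability for these groups. The proofs are local and use no types.
\end{abstract}

\maketitle

\section{Introduction}

The unitary dual of a $p$-adic general linear group \cite{T-GL} has two features which make it easy to describe. A representation can be tested one cuspidal line at a time, and the test is the same on every line. We establish these two features for the classical groups, whose unitary dual is still unknown.

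Fix a non-archimedean local field $F$ of characteristic different from two, and a series of symplectic, orthogonal or unitary groups over $F$. We write $\nu=|\det|$, and use $\times$ and $\rtimes$ for normalized parabolic induction. Let $\sigma$ be an irreducible cuspidal representation of a group of the series. For an irreducible unitarizable cuspidal representation $\rho$ of a general linear group put
$$
X_\rho=\{\nu^x\rho,\ \nu^x\tilde\rho\ ;\ x\in\R\}.
$$
If $\pi$ is irreducible with partial cuspidal support $\sigma$, then by C.~Jantzen \cite{J1} there is a unique irreducible $X_\rho(\pi)$ supported by $X_\rho\cup\{\sigma\}$ such that $\pi\h\theta\rtimes X_\rho(\pi)$ for some irreducible $\theta$ supported outside $X_\rho$. These components determine $\pi$. If $\rho\cong\tilde\rho$, there is a unique $\alpha_{\rho,\sigma}\ge0$ such that $\nu^{\alpha_{\rho,\sigma}}\rho\rtimes\sigma$ reduces \cite{Si}. For two pairs $(\rho,\sigma)$ with the same reducibility point $\alpha\in\frac12\Z$, M.~Tadi\'c \cite[\S12]{T} defines a bijection $E$ between the irreducible representations supported by the two lines (there are two such bijections if $\alpha=0$). He asks:

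\smallskip
\noindent{\bf Preservation.} Is $\pi$ unitarizable exactly when all $X_\rho(\pi)$ are?

\smallskip
\noindent{\bf Independence.} Is $\pi$ unitarizable exactly when $E(\pi)$ is?
\smallskip

The main theorem of \cite{T} concerns a unitarizable $\pi$ with a component $X_\rho(\pi)$ which has the infinitesimal character of a generalized Steinberg representation. It says that this component is the generalized Steinberg representation or its dual, and is therefore unitarizable if $\operatorname{char}F=0$. Further evidence comes from explicit classifications. These cover generic and unramified representations \cite{LMT,MuT}, and corank at most three \cite{T-3}. For $Sp(2n)$ and split $SO(2n+1)$ in characteristic zero they also cover corank four \cite{LLW}, good parity \cite{AM} and purely bad parity \cite{Lo}. In addition, H.~Atobe and A.~M\'inguez \cite{AM} prove for these two series that the good parity part of a unitarizable representation is unitarizable. We answer both questions in general.

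\begin{theorem}\label{th-pres}
An irreducible representation $\pi$ of a classical group is unitarizable if and only if all $X_\rho(\pi)$ are unitarizable.
\end{theorem}

\begin{theorem}\label{th-ind}
Suppose $\alpha_{\rho_1,\sigma_1}=\alpha_{\rho_2,\sigma_2}=\alpha$, where the two pairs may belong to different series and to different fields. The categories of finite length representations supported by $X_{\rho_1}\cup\{\sigma_1\}$ and by $X_{\rho_2}\cup\{\sigma_2\}$ are equivalent, by an equivalence which commutes with parabolic induction and preserves unitarizability. If $\alpha\in\frac12\Z$, it induces the bijection $E$ (and either of the two if $\alpha=0$).
\end{theorem}

Together with the case of one line \cite{HT,HJ}, Theorem \ref{th-pres} gives the main theorem of \cite{T}, without the restriction to characteristic zero.

Both theorems come from a comparison with a graded Hecke algebra. Let $W_n$ be the group of signed permutations, with simple reflections $s_1,\dots,s_n$ and longest element $w_0=-1$. The algebra $\HH_n(\alpha)$ is generated by the group algebra $\C[W_n]=\bigoplus\C t_w$ and commuting elements $x_1,\dots,x_n$, with the relations
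$$
t_{s_j}x_j-x_{j+1}t_{s_j}=1\quad(j<n),\qquad t_{s_n}x_n+x_nt_{s_n}=2\alpha,
$$
and $t_sx_j=x_jt_s$ whenever the simple reflection $s$ fixes $x_j$. Unitarizability refers to the conjugate-linear anti-involution $t_w^*=t_w^{-1}$, $x_j^*=t_{w_0}x_jt_{w_0}$. A module is \emph{real} if it is finite dimensional and the $x_j$ have real eigenvalues.

\begin{theorem}\label{th-main}
Let $\rho_1,\dots,\rho_m$ be inequivalent selfcontragredient cuspidal representations, and put $\alpha_i=\alpha_{\rho_i,\sigma}$. Consider the irreducible subquotients $\pi$ of the representations $y_1\times\dots\times y_n\rtimes\sigma$ in which $n_i$ of the $y_j$ lie in $X_{\rho_i}$, $n=\sum n_i$. They are in bijection with the tuples $(N_1,\dots,N_m)$ of irreducible real $\HH_{n_i}(\alpha_i)$-modules, in such a way that $X_{\rho_i}(\pi)$ corresponds to $N_i$, and $\pi$ is unitarizable if and only if all $N_i$ are.
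\end{theorem}

No assumption is made on the reducibility points. We also obtain, for classical groups, the analogue of a conjecture of J.~Bernstein \cite{Be} which was proved for general linear groups in \cite{T-GL}.

\begin{theorem}\label{th-dual}
The Aubert--Schneider--Stuhler involution preserves unitarizability for the classical groups.
\end{theorem}

We now say what is new in the proof and what is borrowed. The bijection in Theorem \ref{th-main} is essentially known from the work of V.~Heiermann \cite{He}, G.~Lusztig \cite{Lu} and M.~Solleveld \cite{So2}, and Hermitian duals have been studied in that setting in \cite{OS}. The point is positivity. Comparisons of unitarizability with Hecke algebras go back to D.~Barbasch and A.~Moy \cite{BM1,BM2}, who used the signature characters of D.~Vogan \cite{V}. They were extended in \cite{BC}, and by D.~Ciubotaru \cite{C}, from whom we take the idea of using all compact open subgroups and the cocenter. These works need a type. In odd residual characteristic the types of \cite{MS} open that route for classical groups, but we do not follow it.

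With a type, a Hecke module is a subspace of the representation and inherits its inner product. Without one, we work with a family of induced representations and construct on it a Hermitian form with values in the Hecke algebra. This transports invariant forms. It is then not clear that the positive forms on the various tempered modules are all transported with the same sign. We prove this in Proposition \ref{key}, by connecting each tempered representation to $\sigma$ through complementary series of \emph{larger} groups. Similar passages to larger groups are used to prove or disprove unitarizability in \cite{Ba,Ha,T,AM}. This step is special to classical groups, and we prove nothing about exceptional ones. Nor do we classify the unitarizable $\HH_n(\alpha)$-modules, which is what now remains of the unitarizability problem.

Section \ref{notation} fixes notation. Section \ref{equiv} constructs the equivalence of categories, and Section \ref{forms} the transport of forms. Section \ref{signatures} deals with signatures in families, and Section \ref{sec-key} with the tempered case. The comparison is completed in Section \ref{proof}, and the theorems above are deduced in Section \ref{lines}. The last section collects what is needed for even orthogonal and unitary groups.

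\section{Notation and preliminaries}\label{notation}

We follow the notation of \cite{T}. General facts about $p$-adic groups can be found in \cite{R,W}. Sesquilinear forms are linear in the first variable and are allowed to be degenerate. The Hermitian dual of $V$ is $V^h$. A constituent is an irreducible subquotient.

For $\rho$ unitarizable cuspidal and $\Delta=[a,b]=\{\nu^a\rho,\nu^{a+1}\rho,\dots,\nu^b\rho\}$, put $\cc(\Delta)=(a+b)/2$, and let $\delta(\Delta)$ be the irreducible subrepresentation of $\nu^b\rho\times\dots\times\nu^a\rho$. Suppose $\cc(\Delta')<\cc(\Delta)$. By \cite{Z}, $\delta(\Delta)\times\delta(\Delta')$ has a constituent which embeds in $\delta(\Delta')\times\delta(\Delta)$. It has another one only if the segments are linked, and this is $\delta(\Delta\cup\Delta')\times\delta(\Delta\cap\Delta')$. Recall also that $\theta\rtimes\pi$ and $\tilde\theta\rtimes\pi$ have the same constituents.

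Fix $\rho\cong\tilde\rho$. In the Grothendieck group, let $\nu^x\rho\otimes D_x\pi$ be the sum of the terms of the form $\nu^x\rho\otimes *$ in the Jacquet module of $\pi$ for the appropriate maximal parabolic subgroup. For general linear groups define $D'_x$ in the same way from the terms $*\otimes\nu^x\rho$. The structure formula \cite{T-Str} gives
\begin{equation}\label{leibniz}
D_x(\theta\rtimes\pi)=(D_x\theta+D'_{-x}\theta)\rtimes\pi+\theta\rtimes D_x\pi .
\end{equation}
The only nonzero values on $\delta([a,b])$ are $D_b=\delta([a,b-1])$ and $D'_a=\delta([a+1,b])$.

We use one more property of the Jantzen decomposition (\cite{J1}; see \cite[\S8]{T}). Let $X$ be a set of cuspidal representations with $\tilde X=X=\nu X$. If $\Delta\subseteq X$, and $\tau$ is irreducible and supported by $\sigma$ and the complement of $X$, then
\begin{equation}\label{jantzen}
\delta(\Delta)\rtimes\tau\text{ is irreducible}\iff\delta(\Delta)\rtimes\sigma\text{ is irreducible}.
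\end{equation}

A representation is \emph{weakly real} if it is supported by $\sigma$ and lines $X_\rho$ with $\rho\cong\tilde\rho$. Choose one member from each pair $\{\rho,\tilde\rho\}$ of inequivalent unitarizable cuspidal representations, and let $\mathcal C'$ consist of their twists by $\nu^x$, $x\in\R$.

\begin{theorem}[{\cite[Theorem 4.2]{T-CJM}}]\label{weakly}
Every irreducible $\pi$ can be written uniquely as $\theta\rtimes\pi'$, with $\theta$ supported in $\mathcal C'$ and $\pi'$ weakly real. It is unitarizable if and only if $\theta$ and $\pi'$ are.
\end{theorem}

The reason applies to all our groups. Every constituent of $\theta\rtimes\pi'$ has a term of the shape (supported in $\mathcal C'$)$\,\otimes\,$(weakly real) in its Jacquet module, and $\theta\otimes\pi'$ is the only such term, with multiplicity one. This gives irreducibility and uniqueness. If $\pi$ is Hermitian, uniqueness makes $\theta$ and $\pi'$ Hermitian, and the induced form is definite only when their forms are.

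An irreducible weakly real representation is the unique irreducible quotient $L$ of a standard module
\begin{equation}\label{standard}
\lambda=\nu^{c_1}\delta_1\times\dots\times\nu^{c_l}\delta_l\rtimes\tau,\qquad c_1\ge\dots\ge c_l>0,
\end{equation}
where $\tau$ is tempered and $\delta_i$ is a selfcontragredient square integrable representation of $GL(g_i)$. Put $\|L\|^2=\sum g_ic_i^2$. Then $L$ occurs once in $\lambda$, and all other constituents have strictly smaller norm \cite[XI.2.13]{BW}. The module $\lambda^h$ is obtained by changing the signs of the $c_i$, and $L$ is its unique irreducible subrepresentation. So up to a scalar $\lambda$ has exactly one nonzero invariant sesquilinear form, and its radical is the maximal proper subrepresentation. In particular $L$ is Hermitian.

A real $\HH_n(\alpha)$-module is \emph{tempered} if all its weights satisfy $x_1+\dots+x_j\le0$ for $1\le j\le n$. We need the following two results.

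\begin{theorem}[Solleveld {\cite[Theorem 6.5]{So1}}]\label{solleveld}
For real $\alpha$, the restrictions to $W_n$ of the irreducible tempered real $\HH_n(\alpha)$-modules form a $\mathbb Q$-basis of the rational representation ring of $W_n$.
\end{theorem}

\begin{theorem}[Abstract Selberg principle; \cite{BB}, and \cite{CH} for all $F$]\label{selberg}
Let $\Pi$ be a finitely generated projective smooth representation of a connected reductive group $G$ over $F$. There is $f\in C_c^\infty(G)$, supported on compact elements, such that $\dim\Hom_G(\Pi,V)=\operatorname{tr}(f|V)$ for all $V$ of finite length.
\end{theorem}

\section{The equivalence of categories}\label{equiv}

Fix $\sigma$, $\rho_i$ and $n_i$ as in Theorem \ref{th-main}. Let $Y$ be the set of sequences
$$
y=(\nu^{x_1}\rho_{i_1},\dots,\nu^{x_n}\rho_{i_n}),\qquad x_j\in\R,
$$
in which $\rho_i$ occurs $n_i$ times. We call $(i_1,\dots,i_n)$ the \emph{colouring} of $y$. Thus $Y$ is a finite union of copies of $\R^n$, and $W=W_n$ acts on it. Let $y^-$ be obtained from $y$ by changing all $x_j$ to $-x_j$. Put $I(y)=y_1\times\dots\times y_n\rtimes\sigma$, a representation of a classical group $G$. Let $\mathcal R$ be the category of finite length representations all of whose constituents occur in some $I(y)$.

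Up to the end of Section \ref{signatures} we also allow the \emph{linear case}, in which $\sigma$ and $s_n$ are omitted, $W$ is the symmetric group and $G$ is a general linear group. The arguments are the same.

\subsection{The algebra}
Let $\OO$ be the ring of complex-valued real analytic functions on $Y$. Put $\beta_{s_j}=x_j-x_{j+1}$ for $j<n$, and $\beta_{s_n}=x_n$. Define locally constant functions $k_s$ as follows: $k_{s_j}$ is $1$ if $i_j=i_{j+1}$ and $0$ otherwise, and $k_{s_n}=\alpha_{i_n}$. In the crossed product of $W$ with the ring of fractions of $\OO$, put
$$
\varphi_s=(1-k_s/\beta_s)\,s,\qquad t_s=\varphi_s+k_s/\beta_s .
$$
This crossed product is presented by the braid relations for the $\varphi_s$, together with $\varphi_s^2=1-k_s^2/\beta_s^2$ and $a\varphi_s=\varphi_s\,s(a)$. The $t_s$ satisfy the Coxeter relations. For one colour this is in \cite{Lu}. In a braid relation which involves two colours, the factors which exchange different colours are plain permutations, and the relation is immediate. So we obtain an algebra
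$$
\HH=\bigoplus_{w\in W}t_w\OO,\qquad a\,t_s=t_s\,s(a)+k_s\partial_sa,\qquad \partial_sa=(a-s(a))/\beta_s .
$$
For a set $J$ of simple reflections put $\HH_J=\bigoplus_{w\in W_J}t_w\OO$. All $\HH$-modules below are finite dimensional unless the contrary is clear. On such a module the $x_j$ have real eigenvalues, and $\OO$ acts through finite jets at the weights $y\in Y$. Induction from the $\HH_J$ defines operations $\times$ and $\rtimes$ on modules.

Let $e\in\OO$ be the characteristic function of the colouring $(1,\dots,1,\dots,m,\dots,m)$. Since $W$ permutes the colourings transitively, $N\mapsto eN$ is an equivalence onto the $e\HH e$-modules. In the classical case the stabilizer of this colouring is $\prod W_{n_i}$. Its $i$-th sign change is conjugate to $s_n$ by a permutation which only exchanges different colours. Hence
\begin{equation}\label{tensor}
\text{$e\HH e$-modules}\ =\ \text{real modules over }\HH_{n_1}(\alpha_1)\otimes\dots\otimes\HH_{n_m}(\alpha_m).
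\end{equation}

\subsection{Intertwining operators}
Realize $I(y)$ by restriction to a good maximal compact subgroup. Its space then depends only on the colouring. It carries an inner product $(\ ,\ )$, which is an invariant pairing of $I(y)$ with $I(y^-)$.

Represent $s_j$, $j<n$, by the permutation of two adjacent general linear blocks, and identify the inducing spaces by the flip. Represent $s_n$ by an isometry which exchanges the last block with its dual and acts by $\pm1$ on the space of the group of $\sigma$. Here identify the inducing spaces by a fixed unitary isomorphism for each $\rho_i$. These choices satisfy the braid relations, and they define standard intertwining operators $I(y)\to I(sy)$.

\begin{lemma}\label{normal}
One can multiply the standard operators by nowhere vanishing analytic functions to obtain operators $A_s(y):I(y)\to I(sy)$, meromorphic in $y$, such that:
\begin{enumerate}
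\item $A_s(sy)A_s(y)=1-k_s^2/\beta_s^2$;
\item $(A_s(y)u,u')=(u,A_s(sy^-)u')$;
\item $A_s-k_s/\beta_s$ is analytic on $Y$;
\item the $A_s$ satisfy the braid relations.
\end{enumerate}
\end{lemma}

\begin{proof}
The standard operator is induced from a corank one operator $J(z)$, $z=\beta_s(y)$. Let $J'(z)$ be the operator in the reverse direction. After rescaling by constants we have $J(z)^*=J'(\bar z)$. The scalar function $j(z)=J'(-z)J(z)$ is then nonnegative on the imaginary axis.

We recall the results of Harish-Chandra and Silberger on $j$ (\cite{Si}, \cite[\S1]{He}). Near the real axis, $j(z)=u(z)(1-k^2/z^2)$ with $u$ holomorphic and nowhere zero. Here $k$ is the nonnegative reducibility point if there is one, and $k=0$ otherwise. So $k=k_s$, and $u(0)>0$. Further, $J$ can have a real pole only at $z=0$ and only if $s$ fixes the colouring, and its leading coefficient there is a scalar. (Indeed, this coefficient followed by evaluation at $1$ kills the part of the Jacquet module which comes from the open cell.)

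Put $A=J/\sqrt u$, with $\sqrt u(0)>0$. Then (1) and (2) hold. By (1), $A$ has no real pole if $k=0$, and has a simple pole with residue $\pm k$ if $k>0$. Changing the sign if necessary, we get (3). We make these choices once for each corank one situation.

Each side of a braid relation is the standard operator of the longest element of a rank two subgroup, multiplied by the same constants and by a function which is positive for small imaginary $x$. At such points, (1) and (2) show that both sides $A$ have the same value of $A^*A$, namely the product of the factors $1-k^2/\beta^2$ over the positive roots of the subgroup. So the two sides agree.
\end{proof}

Let $\II$ be the space of analytic families $f(y)\in I(y)$ which, on each component of $Y$, take values in a finite dimensional space. The group $G$ acts on $\II$. The formulas
$$
fa=af\quad(a\in\OO),\qquad (f\varphi_s)(y)=A_s(sy)f(sy)
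$$
define a right action of the crossed product on meromorphic families, by (1) and (4). By (3), $t_s$ preserves $\II$. So $\II$ is a right $\HH$-module, and we put
$$
\Phi(N)=\II\otimes_\HH N .
$$
Clearly $\Phi(\HH\otimes_\OO\C_y)=I(y)$. More generally, induction in stages shows that $\Phi$ commutes with $\times$ and $\rtimes$.

\begin{proposition}\label{equivalence}
The functor $\Phi$ is an equivalence from finite dimensional $\HH$-modules to $\mathcal R$. The multiplicity of the weight $y$ in $N$ is the multiplicity of $y_1\otimes\dots\otimes y_n\otimes\sigma$ in the Jacquet module of $\Phi(N)$ along the opposite of the standard parabolic subgroup.
\end{proposition}

\begin{proof}
The right adjoint of $\Phi$ is $\Psi(V)=\varinjlim\Hom_G(\II/\mathfrak a\II,V)$, where $\mathfrak a$ runs over the ideals of finite codimension in $\OO^W$. The universal unramified deformation of a cuspidal representation is its projective cover among finite length representations. So second adjointness shows that $\Psi$ is exact and that the weights of $\Psi(V)$ are as stated. In particular $\Psi(V)\neq0$ for $V\ne0$, and $\dim\Psi(I(y))=|W|$ by the geometric lemma.

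We claim that the unit $N\to\Psi\Phi(N)$ is bijective for $N=\HH\otimes_\OO\C_y$. By dimension, it suffices to show that the maps $f\mapsto(ft_w)(y)$ are linearly independent. Up to a nowhere vanishing factor, $(f\varphi_w)(y)(1)$ is the meromorphically continued integral of $f(wy)$ over a Bruhat cell $C_w$ in the flag variety belonging to the colouring of $wy$. The $C_w$ are distinct. Expanding a reduced word gives $t_w=\varphi_w+\sum\varphi_{w'}a_{w'}$ near $y$, with meromorphic $a_{w'}$ and $\dim C_{w'}<\dim C_w$.

Given a linear relation, take a $w$ occurring in it with $\dim C_w$ maximal. Choose $f$, independent of $x$, supported near one point of $C_w$. We may assume that it vanishes on all other cells of dimension at most $\dim C_w$, and that its integral over $C_w$ is nonzero at $y$. Then $(ft_w)(y)(1)\neq0$, while the other terms of the relation vanish on $f$ at $1$. This proves the claim.

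By exactness in $Q$, the unit is bijective for $N=\HH\otimes_\OO Q$, with $Q$ any finite dimensional $\OO$-module. Every $N$ has a presentation by such modules and $\Psi\Phi$ is right exact, so the unit is always bijective. Since $\Psi$ is exact and faithful, the counit is bijective too.
\end{proof}

In the classical case, passing to the opposite parabolic subgroup replaces $y$ by $y^-$. If $eN=N_1\otimes\dots\otimes N_m$, the weights of $N$ are the shuffles of weights of the $N_i$. So Casselman's criterion gives
\begin{equation}\label{temp}
\Phi(N)\text{ is tempered}\iff\text{all $N_i$ are tempered}.
\end{equation}

\section{Hermitian forms}\label{forms}

For $a\in\OO$ put $a^\dagger(y)=\overline{a(y^-)}$. With $w_0$ the longest element of $W$, define
$$
t_w^*=t_w^{-1},\qquad a^*=t_{w_0}\,w_0(a^\dagger)\,t_{w_0}.
$$
This is a conjugate-linear anti-involution of $\HH$. It is the composite of the anti-automorphism $a\mapsto\bar a$, $t_s\mapsto t_s$, the diagram automorphism induced by $y\mapsto w_0y^-$, and conjugation by $t_{w_0}$. Each $\HH_J$ has its own such involution $*_J$. In the classical case, $*$ induces the involution of the introduction on the right hand side of \eqref{tensor}. An invariant form on $N$ is an orthogonal sum of translates of its restriction to $eN$. So $N$ is unitarizable if and only if $eN$ is.

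Define $\epsilon:\HH\to\OO$ by $\epsilon(\sum t_wa_w)=a_1$. Then
\begin{equation}\label{eps}
\epsilon(a^*h)=a^\dagger\epsilon(h),\qquad\epsilon(h^*)=\epsilon(h)^\dagger,\qquad\epsilon(h\HH)=0\implies h=0 .
\end{equation}
Indeed, $\epsilon(t_{w_0}h')$ is the coefficient of $t_{w_0}$ in $h'$, and left multiplication of $h'$ by $a$ multiplies this coefficient by $w_0(a)$. This gives the first formula, and the second follows by taking $h=t_wa$. The third follows from the second and from $h^*=\sum t_w\epsilon(t_w^{-1}h^*)$.

Let $\epsilon_J:\HH\to\HH_J$ be the projection which kills $t_w\OO$ for $w\notin W_J$. It is right $\HH_J$-linear, and $\epsilon_J(h_1^*h)=h_1^{*_J}\epsilon_J(h)$ for $h_1\in\HH_J$. This is clear for $h_1=t_w$. For $h_1\in\OO$ it follows from \eqref{eps} for $\HH$ and $\HH_J$, after multiplying on the right by an arbitrary element of $\HH_J$ and applying $\epsilon$. So, as in \cite{BM3}, an invariant pairing $B$ of $\HH_J$-modules induces the invariant pairing
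$$
(h\otimes v,\ h'\otimes v')\mapsto B(\epsilon_J(h'^*h)v,v')
$$
of the induced modules. It is an orthogonal sum of $|W/W_J|$ copies of $B$.

For $f,g\in\II$ define $G$-invariant expressions
$$
\{f,g\}(y)=(f(y),g(y^-)),\qquad\langle f,g\rangle=\sum_{w\in W}t_w\{f,gt_w\}\in\HH .
$$

\begin{lemma}
We have $\langle fh,gh'\rangle=h'^*\langle f,g\rangle h$ and $\langle g,f\rangle=\langle f,g\rangle^*$.
\end{lemma}

\begin{proof}
By (2) of Lemma \ref{normal}, $\{f\varphi_s,g\}=s\{f,g\varphi_s\}$. Since $\beta_s^\dagger=-\beta_s$, this gives
$$
\{ft_s,g\}=s\{f,gt_s\}+k_s\partial_s\{f,g\}.
$$
With $a_w=\{f,gt_w\}$ we get
$$
\langle ft_s,g\rangle=\sum_w t_w\big(s(a_{ws})+k_s\partial_sa_w\big)=\sum_w t_wa_wt_s=\langle f,g\rangle t_s .
$$
Linearity over $\OO$ in $f$ is clear, and so is $\langle f,gt_w\rangle=t_w^{-1}\langle f,g\rangle$. By \eqref{eps}, a right $\HH$-linear map $\II\to\HH$ which is killed by $\epsilon$ is zero. Note that $\epsilon\langle f,g\rangle=\{f,g\}$, $\{f,ga\}=a^\dagger\{f,g\}$ and $\{g,f\}^\dagger=\{f,g\}$. So this remark applies first to $f\mapsto\langle f,ga\rangle-a^*\langle f,g\rangle$, and then to $f\mapsto\langle g,f\rangle^*-\langle f,g\rangle$.
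\end{proof}

An invariant pairing $B$ of $N$ with $N'$ therefore gives a $G$-invariant pairing
$$
\Phi(B)(f\otimes v,\ g\otimes v')=B(\langle f,g\rangle v,v')
$$
of $\Phi(N)$ with $\Phi(N')$. It is Hermitian if $B$ is.

\begin{proposition}\label{transport}
The construction $B\mapsto\Phi(B)$ commutes with parabolic induction of pairings, up to a positive constant. It defines a natural isomorphism $\Phi(N^h)\cong\Phi(N)^h$. In particular, it is a bijection on invariant Hermitian forms, and it preserves radicals and orthogonal complements of submodules.
\end{proposition}

\begin{proof}
Let $B$ be induced from a pairing $B_J$. Then $\Phi(B)$ takes $f\otimes1\otimes v$ and $g\otimes1\otimes v'$ to $B_J(\epsilon_J\langle f,g\rangle v,v')$. By induction in stages, $\epsilon_J\langle f,g\rangle=\sum_{w\in W_J}t_w\{f,gt_w\}$ is the integral, over the maximal compact subgroup, of the corresponding form for the Levi subgroup. The latter is the product of the forms of the factors. This proves the first claim.

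Taking $J=\emptyset$, we see that the natural map $\Phi(N^h)\to\Phi(N)^h$ is bijective for $N=\HH\otimes_\OO Q$. Both sides are exact in $N$, so a presentation by such modules gives the general case.
\end{proof}

\section{Signatures in families}\label{signatures}

We consider self-adjoint idempotents $p$ of two kinds. Those of the first kind lie in the finite dimensional algebra generated by the $t_w$ and the locally constant functions. Those of the second kind are the central idempotents of irreducible representations of compact open subgroups $K$ of $G$; we write $e_K$ for that of the trivial representation. Let $B$ be an invariant Hermitian form on $N$. For $p$ of the first kind, let $\dim_pN$ be the dimension of $pN$, and let $\sig_p(N,B)$ be the number of positive minus the number of negative squares of $B$ on $pN$. For $p$ of the second kind, use $p\Phi(N)$ and $\Phi(B)$ instead. Extend $\dim_\pp$ and $\sig_\pp$ linearly to finite formal combinations $\pp$ of idempotents of both kinds.

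The signature of a Hermitian space is the sum of the signatures of a subspace and of its orthogonal complement. So by Proposition \ref{transport},
\begin{equation}\label{add}
\sig_\pp(N,B)=\sig_\pp(U,B)+\sig_\pp(U^\perp,B)
\end{equation}
for every submodule $U$. The radical contributes nothing. By induction on the length, $\sig_\pp(N,B)=0$ if $\sig_\pp$ vanishes for all invariant forms on the constituents of $N$.

By a \emph{family} we mean modules $N_r=\HH\otimes_{\HH_J}M_r$, $r\in\R$, where $M_r$ is obtained from a fixed module by translating $x$ by $r$ times a $W_J$-invariant vector. They are realized on one space, on which the $t_w$ act independently of $r$ and the $x_j$ act polynomially in $r$. The representations $\Phi(N_r)$ are induced from unramified twists of one representation. Hence $\dim_\pp N_r$ is constant.

Invariance of a form on $N_r$ is a linear condition with polynomial coefficients. Suppose that it has a nonzero solution for infinitely many $r$. Then it has a nonzero polynomial solution. Taking a Hermitian or anti-Hermitian part and dividing by common real zeros, we get a polynomial family $B_r$ of invariant Hermitian forms with $B_r\ne0$ for all real $r$.

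The next lemma is Vogan's description of signatures \cite[\S3]{V}, with one filtration serving both kinds of idempotents.

\begin{lemma}\label{filtration}
Let $B_r$ be a polynomial family of invariant Hermitian forms on $N_r$, and let $c\in\R$. There are submodules $N_c=N^0\supseteq N^1\supseteq\cdots$ with invariant Hermitian forms $B^j$, such that $B^0=B_c$, the radical of $B^j$ is $N^{j+1}$, and for every $\pp$ and small $\eta>0$,
$$
\sig_\pp(N_{c\pm\eta},B_{c\pm\eta})=\sum_{j\ge0}(\pm1)^j\sig_\pp(N^j,B^j).
$$
\end{lemma}

\begin{proof}
Take $c=0$. Expanding in $r$, we get a free $\C[[r]]$-module $\NN$ with an action of $\HH$ and a form $\mathbf B$. Put $\NN^j=\{v;\ \mathbf B(v,\NN)\subseteq r^j\C[[r]]\}$. Let $N^j$ be the image of $\NN^j$ in $N_0$, and let $B^j$ be the coefficient of $r^j$ in $\mathbf B$. Diagonalizing $\mathbf B$ shows that $B^j$ is well defined with radical $N^{j+1}$.

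Let $S_l$ be the value of $\sig_\pp$ on the finite dimensional module $\NN/r^l\NN$, with the form given by the coefficient of $r^{l-1}$ in $\mathbf B$. Put $S_0=S_{-1}=0$. In $\NN/r^{j+1}\NN$, the orthogonal complement of the image of $\NN^j$ is the image of $r\NN+\NN^{j+1}$. So \eqref{add} gives
$$
S_{j+1}=\sig_\pp(N^j,B^j)+S_{j-1}.
$$
It remains to show that $\sig_\pp(N_{\pm\eta},B_{\pm\eta})=S_{2l+1}\pm S_{2l}$ for large $l$. We may assume that $\pp$ is a single idempotent $p$.

In both cases $\sig_p(N_r,B_r)$ is the signature of an analytic family of Hermitian forms on a fixed finite dimensional space, and $S_l$ is the signature of the corresponding truncation of this family. For the first kind this is clear. For the second kind, pull $\Phi(B_r)(p\,\cdot,\cdot)$ back to the vectors in $\II\otimes_\OO N_r$ fixed by a small open subgroup of the maximal compact subgroup. Such a family can be diagonalized over convergent power series, with entries $0$ or $\pm r^j$. An entry $\pm r^j$ contributes $\pm1$ to $S_l$ if $l-j$ is positive and odd, and $0$ otherwise. The formula follows.
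\end{proof}

We say that an irreducible representation $\Phi(N)$ \emph{has sign} $\varepsilon=\pm1$ if $N$ has a positive definite invariant form $B$ and $\varepsilon\Phi(B)$ is positive definite. Thus it has a sign exactly when both $N$ and $\Phi(N)$ are unitarizable. The representations $\sigma$ and $\rho_i$ have sign $+1$.

\begin{lemma}\label{signs}
\begin{enumerate}
\item If $\pi_1,\pi_2$ have signs $\varepsilon_1,\varepsilon_2$, then every constituent of $\pi_1\times\pi_2$, or of $\pi_1\rtimes\pi_2$, has sign $\varepsilon_1\varepsilon_2$.
\item Let $\delta$ be square integrable. Let $\Pi_r$ be $\nu^r\delta\times\nu^{-r}\delta$ or $\nu^r\delta\rtimes\tau$. Suppose that $\Pi_r$ is irreducible for $0\le r<c$, and that $\Pi_0$ has sign $\varepsilon$. Then every constituent of $\Pi_c$ has sign $\varepsilon$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) follows from Proposition \ref{transport}. In (2), write $\Pi_r=\Phi(N_r)$. These representations are Hermitian for $0\le r<c$. Choose a nowhere vanishing polynomial family $B_r$, with $B_0$ positive definite. By irreducibility, $B_r$ is nondegenerate on $[0,c)$, so all signatures are constant there. Lemma \ref{filtration} at $c$ gives
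$$
\sum_j(-1)^j\sig_1(N^j,B^j)=\dim N_c,\qquad\varepsilon\sum_j(-1)^j\sig_{e_K}(N^j,B^j)=\dim\Pi_c^K
$$
for all $K$. Hence the layers $N^j/N^{j+1}$ exhaust $N_c$, and both $(-1)^jB^j$ and $\varepsilon(-1)^j\Phi(B^j)$ are positive definite on them.
\end{proof}

\section{Key proposition}\label{sec-key}

\begin{proposition}\label{key}
Every irreducible tempered weakly real representation of a classical group has sign $+1$.
\end{proposition}

We first show that it has a sign. By \eqref{temp}, this amounts to the following known fact. The integral in the proof is suggested by \cite{HO}.

\begin{lemma}\label{hecke-temp}
An irreducible tempered real $\HH_n(\alpha)$-module is unitarizable.
\end{lemma}

\begin{proof}
For a real linear form $\xi=\sum\xi_jx_j$ put $\hat\xi=\xi-\frac12\sum_{\beta>0}k_\beta\langle\xi,\beta^\vee\rangle t_{s_\beta}$. Here $k_\beta=1$ for $\beta=x_i\pm x_j$, and $k_\beta=\alpha$ for $\beta=x_i$. The relations give $t_w\hat\xi t_w^{-1}=\widehat{w\xi}$, and hence $\hat\xi^*=-\hat\xi$.

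Let $C=\{\xi_1\ge\dots\ge\xi_n\ge0\}$ and $\ell(\xi)=\sum\xi_j$. Take a $W_n$-invariant inner product $(\ ,\ )_0$ on the module. For $\eta>0$ put
$$
q(u,v)=\int_Ce^{-\eta\ell(\xi)}(e^\xi u,e^\xi v)_0\,d\xi,\qquad Q_\eta(u,v)=\sum_wq(t_wu,t_wv).
$$
The integral converges by temperedness. Integration by parts gives
$$
q(\zeta u,v)+q(u,\zeta v)=\eta\ell(\zeta)q(u,v)-\sum_s\langle\zeta,\beta_s^\vee\rangle q_s(u,v)
$$
for every real linear form $\zeta$, where $q_s$ is a multiple of the integral over the wall of $C$ fixed by $s$. On that wall $\xi$ commutes with $t_s$, so $q_s$ is $t_s$-invariant.

Now expand $Q_\eta(\hat\zeta u,v)+Q_\eta(u,\hat\zeta v)$. The terms with $q_s$ cancel under $w\mapsto sw$, and those with $t_{s_\beta}$ cancel under $w\mapsto s_\beta w$. What remains is $O\big(\eta\,Q_\eta(u,u)^{1/2}Q_\eta(v,v)^{1/2}\big)$. Normalize $Q_\eta$ to have trace one, and take a limit point as $\eta\to0$. It is a nonzero positive semidefinite invariant form, and it is definite by irreducibility.
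\end{proof}

\begin{lemma}\label{steinberg}
If $\cc(\Delta)=0$, then $\delta(\Delta)$ has sign $+1$.
\end{lemma}

\begin{proof}
Write $\delta_l=\delta(\Delta)$ when $\Delta$ has $l$ elements. The corresponding module is Hermitian and one dimensional, so $\delta_l$ has a sign $\varepsilon_l$. We have $\varepsilon_0=\varepsilon_1=1$. The representation $\nu^r\delta_l\times\nu^{-r}\delta_l$ is irreducible for $0\le r<\frac12$, and has the constituent $\delta_{l+1}\times\delta_{l-1}$ at $r=\frac12$. By Lemma \ref{signs}, $\varepsilon_{l+1}\varepsilon_{l-1}=\varepsilon_l^2=1$.
\end{proof}

Call $\nu^x\rho$ \emph{aligned} if $x\in\pm\alpha_{\rho,\sigma}+\Z$. Call a segment or an irreducible representation aligned if all the cuspidal representations of general linear groups in its support are aligned. The next lemma is a case of results of \cite{T-irr,LT}. We include a proof which covers all our groups and all real $\alpha_{\rho,\sigma}$.

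\begin{lemma}\label{irr}
If $\tau$ is aligned and $\Delta$ is not, then $\delta(\Delta)\rtimes\tau$ is irreducible.
\end{lemma}

\begin{proof}
By \eqref{jantzen} we may take $\tau=\sigma$. Write $\Delta=[a,b]$; we may assume $a+b\ge0$. We use induction on $b-a$, the case $a=b$ being clear. By \eqref{leibniz} and induction, the Jacquet module which is computed by the $D_x$ has two constituents. So if $\delta(\Delta)\rtimes\sigma$ reduces, it has a constituent $\gamma$ with
$$
D_b\gamma=\delta([a,b-1])\rtimes\sigma,\qquad D_x\gamma=0\quad(x\neq b).
$$

If $a+b\ne0,1$, then $D_{-a}D_b\gamma\neq0$ and $\nu^b\rho\times\nu^{-a}\rho$ is irreducible. Hence $D_{-a}\gamma\ne0$, a contradiction.

If $a+b=0$, then $D_bD_b\gamma=\delta([a+1,b-1])\rtimes\sigma$ is irreducible. But it is divisible by $2$, because $\nu^b\rho\times\nu^b\rho$ is irreducible.

If $a+b=1$ and $b>1$, then $D_{b-1}D_{b-1}D_b\gamma\ne0$. Both irreducible representations of the general linear group with exponents $b,b-1,b-1$ are products of $\nu^{b-1}\rho$ with another representation. So $D_{b-1}\gamma\ne0$, a contradiction.

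Finally let $\Delta=[0,1]$. The $\HH_2(\alpha)$-module of $\gamma$ has the single weight $(-1,0)$. The element $t_{s_1}(x_1-x_2)-1$ carries generalized weight vectors of weight $(-1,0)$ to those of weight $(0,-1)$, so it acts by zero. Thus $x_1-x_2=t_{s_1}$ is an involution whose only eigenvalue is $-1$, and $x_2=x_1+1$. Then $x_2$ commutes with $t_{s_2}$, and $t_{s_2}x_2=\alpha$. Since $x_2$ is nilpotent, $\alpha=0$. So $\Delta$ is aligned, a contradiction.
\end{proof}

\begin{lemma}\label{ends}
Let $\tau$ and $\Gamma$ be aligned, with $|\cc(\Gamma)|\le\frac12$. If $\tau$ has sign $\varepsilon$, then so does every constituent of $\delta(\Gamma)\rtimes\tau$.
\end{lemma}

\begin{proof}
We may assume $c=\cc(\Gamma)\ge0$. Write $\Gamma=\nu^c\Gamma_0$. The exponents of $\Gamma_0$ lie in $\frac12\Z$, so $\nu^r\Gamma_0$ is aligned only if $r\in\pm c+\Z$. This fails for $0\le r<c$, since $c\le\frac12$. Now apply Lemmas \ref{irr}, \ref{steinberg} and \ref{signs}.
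\end{proof}

For irreducible weakly real $\pi$, let $\cc(\pi)$ be the least $\cc(\Delta)$ such that $\pi\h\delta(\Delta)\rtimes\pi'$ for some irreducible $\pi'$. Put $\cc(\sigma)=+\infty$. By Casselman's criterion and the Langlands classification, $\pi$ is tempered if and only if $\cc(\pi)\ge0$.

Suppose that $\pi\h\delta(\Delta)\rtimes\pi'$ and $\pi'\h\delta(\Delta')\rtimes\pi''$, with $\cc(\Delta')<\cc(\Delta)$. Then $\pi\h\theta\rtimes\pi''$ for a constituent $\theta$ of $\delta(\Delta)\times\delta(\Delta')$. Therefore
\begin{equation}\label{dicho}
\cc(\pi)\le\cc(\Delta'),\quad\text{or $\Delta,\Delta'$ are linked and }\ \cc(\pi)\le\cc(\Delta\cup\Delta')<\cc(\Delta).
\end{equation}

\begin{lemma}\label{minimal}
If $\pi\h\delta(\Delta)\rtimes\pi'$ with $\cc(\Delta)=\cc(\pi)$, then $\cc(\pi')\ge\cc(\pi)$. If $\cc(\pi)>0$, then $\pi$ is aligned.
\end{lemma}

\begin{proof}
The first claim follows from \eqref{dicho}. For the second, $\pi'$ is aligned by induction. If $\Delta$ were not aligned, Lemma \ref{irr} would give $\pi\cong\delta(\Delta)\rtimes\pi'\cong\delta(\tilde\Delta)\rtimes\pi'$, and so $\cc(\pi)<0$.
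\end{proof}

\begin{proof}[Proof of Proposition \ref{key}]
We use induction on $n$. Let $\pi\neq\sigma$ be tempered. It has a sign by Lemma \ref{hecke-temp}. Choose $\pi\h\delta(\Delta)\rtimes\pi'$ with $\Delta=[a,b]$ and $\cc(\Delta)=\cc(\pi)$. By Lemma \ref{minimal}, $\pi'$ is tempered, so it has sign $+1$. If $\cc(\pi)=0$, we conclude by Lemmas \ref{steinberg} and \ref{signs}. If $0<\cc(\pi)\le\frac12$, we conclude by Lemmas \ref{minimal} and \ref{ends}.

Assume $\cc(\pi)>\frac12$. Then $\pi$ is aligned, $b>\frac12$, and $\pi\h\nu^b\rho\rtimes\tau$ for an irreducible aligned $\tau$. We claim that $\tau$ is tempered. Otherwise apply \eqref{dicho} to $[b,b]$ and a segment $\Delta'$ with $\cc(\Delta')<0$. Either $\cc(\pi)<0$, or $\Delta'$ ends at $b-1$ and $\cc(\pi)\le\cc(\Delta')+\frac12<\frac12$. Both are impossible. So $\tau$ has sign $+1$.

Choose $a'\in b+\Z$ with $0<a'+b\le1$. Then $a'\le b-1$. Put $\Gamma=[a',b]$ and $\Gamma^-=[a',b-1]$. These segments are aligned, with $0<\cc(\Gamma)\le\frac12$ and $-\frac12<\cc(\Gamma^-)\le0$. By Lemma \ref{ends}, the constituents of $\delta(\Gamma)\rtimes\tau$ have sign $+1$, and those of $\delta(\Gamma^-)\rtimes\pi$ have the sign of $\pi$. It suffices to find a common constituent.

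In the Grothendieck group, $\delta(\Gamma^-)\times\nu^b\rho=\delta(\Gamma)+\theta$ with $\theta$ irreducible. Hence
$$
\delta(\Gamma^-)\rtimes\pi\ \le\ \delta(\Gamma)\rtimes\tau+\theta\rtimes\tau .
$$
We have $D_b\theta=0$, because $D_b(\delta(\Gamma^-)\times\nu^b\rho)=\delta(\Gamma^-)=D_b\delta(\Gamma)$. Also $D'_{-b}\theta=0$, because $-b<a'$. Let $j$ be maximal with $D_b^j\tau\ne0$. By \eqref{leibniz}, $D_b^{j+1}(\theta\rtimes\tau)=\theta\rtimes D_b^{j+1}\tau=0$. On the other hand $D_b\pi\ge\tau$ by Frobenius reciprocity, so
$$
D_b^{j+1}(\delta(\Gamma^-)\rtimes\pi)\ \ge\ \delta(\Gamma^-)\rtimes D_b^j\tau\neq0 .
$$
A constituent of $\delta(\Gamma^-)\rtimes\pi$ on which $D_b^{j+1}$ is nonzero must therefore occur in $\delta(\Gamma)\rtimes\tau$.
\end{proof}

\section{Proof of the main result}\label{proof}

In this section $G$ is a classical group.

\begin{lemma}\label{vanish}
Suppose that $\dim_\pp N=0$ whenever $\Phi(N)$ is irreducible and tempered. Then $\dim_\pp N=0$ and $\sig_\pp(N,B)=0$ for all $N$ and $B$.
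\end{lemma}

\begin{proof}
By \eqref{add} it suffices to treat irreducible $L=\Phi(N)$. If $L$ is tempered, Proposition \ref{key} gives $\sig_\pp(N,B)=\pm\dim_\pp N=0$ for $B\neq0$.

Define the size of a cuspidal support as the sum of $gx^2$ over its members $\nu^x\rho$, where $\rho$ is a representation of $GL(g)$. Let $L$ be the quotient of \eqref{standard}, and let $d(L)$ be the size of the cuspidal support of $\delta_1\otimes\dots\otimes\delta_l\otimes\tau$. The size of the cuspidal support of $L$ is $d(L)+\|L\|^2$. So the other constituents of a standard module have larger $d$ than its Langlands quotient. By Theorem \ref{solleveld} and \eqref{temp}, $d$ takes only finitely many values on $\mathcal R$. We use descending induction on $d$.

Replace $c_i$ by $rc_i$ in \eqref{standard}. We get a family $\Phi(N_r)$, and a nowhere vanishing polynomial family of invariant Hermitian forms $B_r$. For $r>0$ the radical of $B_r$ is the maximal proper submodule, and its constituents have $d>d(L)$. By induction and Lemma \ref{filtration}, $\sig_\pp(N_r,B_r)$ is locally constant on $(0,1]$. All constituents of $\Phi(N_0)$ are tempered, so Lemma \ref{filtration} at $0$ shows that this function vanishes for small $r>0$. Its value at $r=1$ is that of $\sig_\pp$ on $L$, which is therefore zero. Finally, $\dim_\pp N_1=\dim_\pp N_0=0$, and the radical of $B_1$ contributes zero by induction. So $\dim_\pp N=0$.
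\end{proof}

\begin{theorem}\label{positive}
An invariant Hermitian form $B$ on a finite dimensional $\HH$-module $N$ is positive definite if and only if $\Phi(B)$ is.
\end{theorem}

\begin{proof}
Fix a compact open subgroup $K$. Consider the central idempotents of the group algebra of $\prod W_{n_i}$, multiplied by $e$. By Theorem \ref{solleveld} and \eqref{temp}, some combination $\pp$ of them satisfies $\dim_\pp=\dim_{e_K}$ on all irreducible tempered modules. Apply Lemma \ref{vanish} to $\pp-e_K$. If $B$ is positive definite, we get
$$
\sig_{e_K}(N,B)=\sig_\pp(N,B)=\dim_\pp N=\dim\Phi(N)^K .
$$
So $\Phi(B)$ is positive definite on $\Phi(N)^K$ for every $K$.

For the converse, let $P$ be the parabolic subgroup from which some $I(y)$ is induced. Let $K_M$ be a small compact open subgroup of its Levi factor $M$. Let $\Pi$ be parabolically induced from $C_c^\infty(M/K_M)$. By Bernstein's theorems, $\Pi$ is finitely generated and projective, and $\Hom_G(\Pi,V)$ is the space of $K_M$-fixed vectors in the opposite Jacquet module of $V$. The parts of $N$ belonging to the various colourings have equal dimensions. So Proposition \ref{equivalence} gives
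$$
\dim\Hom_G(\Pi,\Phi(N))=c\,\dim N,
$$
with $c>0$ independent of $N$.

Take $f$ as in Theorem \ref{selberg}. Every compact element lies in a compact open subgroup, so $f$ is a finite sum of functions supported in compact open subgroups. The trace of such a function is a finite combination of multiplicities of irreducible representations of that subgroup. Hence $\dim N=\dim_\pp N$ for all $N$, with $\pp$ a combination of idempotents of the second kind. Apply Lemma \ref{vanish} to $\pp-1$. If $\Phi(B)$ is positive definite, we get
$$
\sig_1(N,B)=\sig_\pp(N,B)=\dim_\pp N=\dim N .\qedhere
$$
\end{proof}

\begin{proof}[Proof of Theorem \ref{th-main}]
The bijection is $\pi=\Phi(N)$, $eN=N_1\otimes\dots\otimes N_m$. By Theorem \ref{positive}, $\pi$ is unitarizable if and only if this tensor product is. That holds if and only if every $N_i$ is unitarizable: one restricts a positive form to a copy of $N_i$, or takes the product of positive forms.

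Consider the part of $N$ on which the last $n_i$ colours equal $i$. It is a module over the product of an algebra of the linear case with $\HH_{n_i}(\alpha_i)$, and is $N_i$-isotypic for the second factor. Choose an irreducible submodule $N'\otimes N_i$. Then $\pi$ is a quotient of $\Phi(N')\rtimes\Phi(N_i)$. Since $\pi$ and $\Phi(N_i)$ are Hermitian, $\pi\h\Phi(N')^h\rtimes\Phi(N_i)$. The first factor is supported outside $X_{\rho_i}$. So $X_{\rho_i}(\pi)=\Phi(N_i)$.
\end{proof}

\section{Cuspidal lines, independence and duality}\label{lines}

\begin{proof}[Proof of Theorem \ref{th-pres}]
For weakly real $\pi$, apply Theorem \ref{th-main} to $\pi$ and to each of its components. In general write $\pi=\theta\rtimes\pi'$ as in Theorem \ref{weakly}, and write $\theta=\prod\theta_\rho$ according to lines. The components of $\pi$ are those of $\pi'$ and the $\theta_\rho\rtimes\sigma$. By \cite{T-GL}, $\theta$ is unitarizable if and only if all $\theta_\rho$ are. So the claim follows from Theorem \ref{weakly}.
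\end{proof}

\begin{proof}[Proof of Theorem \ref{th-ind}]
Let $\Phi_1,\Phi_2$ be the functors of the two pairs. They are defined on the same categories of real $\HH_n(\alpha)$-modules, and likewise in the linear case. The equivalence $\Phi_2\Phi_1^{-1}$ commutes with $\times$ and $\rtimes$, and preserves unitarizability by Theorem \ref{positive}.

It takes $\sigma_1$ to $\sigma_2$ and $\nu^x\rho_1$ to $\nu^x\rho_2$. Hence it matches the representations $\delta([a,b])$ of the two lines. It preserves the exponents of Jacquet modules, and so temperedness and square integrability. Therefore it preserves Langlands data.

On tempered representations, $E$ is defined by matching the invariants of \cite{MT} and the labels of \cite{T-temp}. These are specified by a parity, which is read from $\alpha$, by the reducibility of representations $\delta(\Delta)\rtimes\pi$, and by the existence of embeddings into representations $\delta(\Delta_1)\times\dots\times\delta(\Delta_l)\rtimes\pi'$. If $\alpha=0$, one uses in addition a labelling of the two summands of $\rho\rtimes\sigma$. The first three kinds of data are preserved by $\Phi_2\Phi_1^{-1}$. If $\alpha=0$, the sign of $A_{s_n}$ in Lemma \ref{normal} can be chosen freely, and changing it exchanges the two summands. So either labelling can be matched.
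\end{proof}

\begin{proof}[Proof of Theorem \ref{th-dual}]
Write $\pi^t$ for the involution \cite{Au}. We have $(\theta\rtimes\pi')^t=\theta^t\rtimes\pi'^t$ in the Grothendieck group, and the theorem holds for general linear groups \cite{T-GL}. So by Theorem \ref{weakly} we may assume $\pi=\Phi(N)$.

Restriction to $\HH_J$ is right adjoint to induction, so it corresponds to opposite Jacquet functors. Hence $\pi^t$ corresponds to $\sum_J(-1)^{|J|}\HH\otimes_{\HH_J}N$. Following S.~Kato \cite{K}, arrange these modules in a complex by means of the natural surjections, with signs. The maps $t_w\otimes v\mapsto wW_J\otimes t_wv$ identify it with the augmented chain complex of the Coxeter sphere with coefficients in $N$. So its only homology is
$$
\Big\{\sum_w\sgn(w)\,t_w\otimes t_w^{-1}v\ ;\ v\in N\Big\}\subseteq\HH\otimes_\OO N .
$$
In terms of $v$, the element $t_w$ acts here as $\sgn(w)t_w$. Comparing coefficients of $t_{w_0}$, we see that $a\in\OO$ acts as $t_{w_0}w_0(a)t_{w_0}$. Thus the homology is isomorphic to the twist of $N$ by the automorphism $t_w\mapsto\sgn(w)t_w$, $a\mapsto w_0(a)$. This automorphism commutes with $*$, so it preserves unitarizability. Now apply Theorem \ref{positive}.
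\end{proof}

Every $\alpha\in\frac12\Z_{\ge0}$ is a reducibility point for a symplectic or split odd orthogonal group in characteristic zero \cite{Moe}. So the classifications obtained for those groups now apply to all classical groups. We record one instance. Unlike the rest of the paper, it depends on Arthur's classification.

\begin{corollary}
Let $\pi$ be an irreducible aligned weakly real representation of any of our groups, and suppose that its reducibility points $\alpha_{\rho,\sigma}$ lie in $\frac12\Z$. Transfer each $X_\rho(\pi)$ by $E$ to a symplectic or split odd orthogonal group in characteristic zero. Then $\pi$ is unitarizable if and only if all the transfers are of Arthur type.
\end{corollary}

\begin{proof}
The transfers have good parity. By \cite[Theorem 1.1]{AM}, such a representation is unitarizable if and only if it is of Arthur type. Apply Theorems \ref{th-pres} and \ref{th-ind}.
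\end{proof}

\section{The case of even orthogonal and unitary groups}

For the unitary groups of a quadratic extension $F'/F$, the general linear groups and $\nu$ are taken over $F'$. The contragredient of a representation of a general linear group is replaced by its Galois conjugate. Nothing else changes.

In the even orthogonal case $G$ is the full isometry group, split or not. It is disconnected; let $G^\circ$ be the special orthogonal group. The split group $O(2)$ is regarded as having no cuspidal representations. The geometric lemma, the structure formula, the Langlands classification, Casselman's criterion, the Jantzen decomposition and the involution are available for these groups (\cite{Ban,BJ,J2,MT}; see also \cite[\S8]{T}). We used results stated for connected groups in three further places.

First, second adjointness for admissible representations comes from Casselman's pairing, which is canonical and hence invariant under the full Levi subgroup. The norm inequality after \eqref{standard} follows by restriction to $G^\circ$, since a standard module restricts to one standard module or to a sum of two conjugate ones.

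Second, consider the function $j$ in Lemma \ref{normal}. The operator between a parabolic subgroup and its opposite restricts to $G^\circ$ as one such operator, or as a sum of two conjugate ones. So $j$ is the Harish-Chandra function of $G^\circ$ and has the stated form with some $k\ge0$. (It is constant if the unipotent radical is trivial.) The argument about poles uses only the geometric lemma. The proof of Proposition \ref{equivalence} for $n=1$, with this $k$ as the parameter, shows that $\nu^x\rho\rtimes\sigma$ reduces exactly for $x=\pm k$. Hence $k=\alpha_{\rho,\sigma}$.

Third, in the proof of Theorem \ref{positive} we apply Theorem \ref{selberg} to $G^\circ$ and $P\cap G^\circ$. The unipotent radical is the same, and compact open subgroups of $G^\circ$ are compact open in $G$. So the argument is unchanged.

\begin{thebibliography}{99}

\bibitem{AM} H. Atobe and A. M\'inguez, \emph{Unitary dual of $p$-adic split $SO_{2n+1}$ and $Sp_{2n}$: the good parity case (and slightly beyond)}, arXiv:2505.09991.

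\bibitem{Au} A.-M. Aubert, \emph{Dualit\'e dans le groupe de Grothendieck de la cat\'egorie des repr\'esentations lisses de longueur finie d'un groupe r\'eductif $p$-adique}, Trans. Amer. Math. Soc. 347 (1995); erratum, 348 (1996).

\bibitem{Ba} A. I. Badulescu, \emph{On $p$-adic Speh representations}, Bull. Soc. Math. France 142 (2014).

\bibitem{Ban} D. Ban, \emph{Parabolic induction and Jacquet modules of representations of $O(2n,F)$}, Glas. Mat. 34 (1999).

\bibitem{BJ} D. Ban and C. Jantzen, \emph{The Langlands classification for non-connected $p$-adic groups}, Israel J. Math. 126 (2001).

\bibitem{BC} D. Barbasch and D. Ciubotaru, \emph{Unitary equivalences for reductive $p$-adic groups}, Amer. J. Math. 135 (2013).

\bibitem{BM1} D. Barbasch and A. Moy, \emph{A unitarity criterion for $p$-adic groups}, Invent. Math. 98 (1989).

\bibitem{BM2} D. Barbasch and A. Moy, \emph{Reduction to real infinitesimal character in affine Hecke algebras}, J. Amer. Math. Soc. 6 (1993).

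\bibitem{BM3} D. Barbasch and A. Moy, \emph{Unitary spherical spectrum for $p$-adic classical groups}, Acta Appl. Math. 44 (1996).

\bibitem{Be} J. Bernstein, \emph{$P$-invariant distributions on $GL(N)$ and the classification of unitary representations of $GL(N)$ (non-archimedean case)}, Lecture Notes in Math. 1041, Springer, 1984.

\bibitem{BB} P. Blanc and J.-L. Brylinski, \emph{Cyclic homology and the Selberg principle}, J. Funct. Anal. 109 (1992).

\bibitem{BW} A. Borel and N. Wallach, \emph{Continuous cohomology, discrete subgroups, and representations of reductive groups}, 2nd ed., Amer. Math. Soc., 2000.

\bibitem{C} D. Ciubotaru, \emph{Types and unitary representations of reductive $p$-adic groups}, Invent. Math. 213 (2018).

\bibitem{CH} D. Ciubotaru and X. He, \emph{Cocenters of $p$-adic groups, III: Elliptic and rigid cocenters}, Peking Math. J. 4 (2021); arXiv:1703.00378.

\bibitem{Ha} M. Hanzer, \emph{Unitarizability of a certain class of irreducible representations of classical groups}, Manuscripta Math. 127 (2008).

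\bibitem{HJ} M. Hanzer and C. Jantzen, \emph{A method of proving non-unitarity of representations of $p$-adic groups}, J. Lie Theory 22 (2012).

\bibitem{HT} M. Hanzer and M. Tadi\'c, \emph{A method of proving non-unitarity of representations of $p$-adic groups I}, Math. Z. 265 (2010).

\bibitem{HO} G. Heckman and E. Opdam, \emph{Yang's system of particles and Hecke algebras}, Ann. of Math. 145 (1997).

\bibitem{He} V. Heiermann, \emph{Op\'erateurs d'entrelacement et alg\`ebres de Hecke avec param\`etres d'un groupe r\'eductif $p$-adique: le cas des groupes classiques}, Selecta Math. 17 (2011).

\bibitem{J1} C. Jantzen, \emph{On supports of induced representations for symplectic and odd-orthogonal groups}, Amer. J. Math. 119 (1997).

\bibitem{J2} C. Jantzen, \emph{Duality and supports of induced representations for orthogonal groups}, Canad. J. Math. 57 (2005).

\bibitem{K} S. Kato, \emph{Duality for representations of a Hecke algebra}, Proc. Amer. Math. Soc. 119 (1993).

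\bibitem{LMT} E. Lapid, G. Mui\'c and M. Tadi\'c, \emph{On the generic unitary dual of quasisplit classical groups}, Int. Math. Res. Not. (2004).

\bibitem{LT} E. Lapid and M. Tadi\'c, \emph{Some results on reducibility of parabolic induction for classical groups over a local non-archimedean field}, Amer. J. Math. 142 (2020).

\bibitem{LLW} B. Liu, C.-H. Lo and B. Wen, \emph{On corank 4 unitary representations of classical groups}, arXiv:2603.22255.

\bibitem{Lo} C.-H. Lo, \emph{On unitary representations of $p$-adic $Sp_{2n}$ and $SO_{2n+1}$ of purely bad parity}, arXiv:2610.41742.

\bibitem{Lu} G. Lusztig, \emph{Affine Hecke algebras and their graded version}, J. Amer. Math. Soc. 2 (1989).

\bibitem{MS} M. Miyauchi and S. Stevens, \emph{Semisimple types for $p$-adic classical groups}, Math. Ann. 358 (2014).

\bibitem{Moe} C. M\oe glin, \emph{Multiplicit\'e 1 dans les paquets d'Arthur aux places $p$-adiques}, Clay Math. Proc. 13 (2011).

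\bibitem{MT} C. M\oe glin and M. Tadi\'c, \emph{Construction of discrete series for classical $p$-adic groups}, J. Amer. Math. Soc. 15 (2002).

\bibitem{MuT} G. Mui\'c and M. Tadi\'c, \emph{Unramified unitary duals for split classical $p$-adic groups; the topology and isolated representations}, Clay Math. Proc. 13 (2011).

\bibitem{OS} E. Opdam and M. Solleveld, \emph{Hermitian duals and generic representations of $p$-adic groups and affine Hecke algebras}, preprint, 2023.

\bibitem{R} D. Renard, \emph{Repr\'esentations des groupes r\'eductifs $p$-adiques}, Soc. Math. France, 2010.

\bibitem{Si} A. Silberger, \emph{Special representations of reductive $p$-adic groups are not integrable}, Ann. of Math. 111 (1980).

\bibitem{So1} M. Solleveld, \emph{Homology of graded Hecke algebras}, J. Algebra 323 (2010); arXiv:0812.1661.

\bibitem{So2} M. Solleveld, \emph{Endomorphism algebras and Hecke algebras for reductive $p$-adic groups}, J. Algebra 606 (2022).

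\bibitem{T-GL} M. Tadi\'c, \emph{Classification of unitary representations in irreducible representations of general linear group (non-archimedean case)}, Ann. Sci. \'Ecole Norm. Sup. 19 (1986).

\bibitem{T-Str} M. Tadi\'c, \emph{Structure arising from induction and Jacquet modules of representations of classical $p$-adic groups}, J. Algebra 177 (1995).

\bibitem{T-irr} M. Tadi\'c, \emph{On reducibility of parabolic induction}, Israel J. Math. 107 (1998).

\bibitem{T-CJM} M. Tadi\'c, \emph{On reducibility and unitarizability for classical $p$-adic groups, some general results}, Canad. J. Math. 61 (2009).

\bibitem{T-temp} M. Tadi\'c, \emph{On tempered and square integrable representations of classical $p$-adic groups}, Sci. China Math. 56 (2013).

\bibitem{T} M. Tadi\'c, \emph{On unitarizability in the case of classical $p$-adic groups}, arXiv:1709.00626.

\bibitem{T-3} M. Tadi\'c, \emph{Unitarizability in corank three for classical $p$-adic groups}, Mem. Amer. Math. Soc. 286 (2023).

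\bibitem{V} D. Vogan, \emph{Unitarizability of certain series of representations}, Ann. of Math. 120 (1984).

\bibitem{W} J.-L. Waldspurger, \emph{La formule de Plancherel pour les groupes $p$-adiques (d'apr\`es Harish-Chandra)}, J. Inst. Math. Jussieu 2 (2003).

\bibitem{Z} A. Zelevinsky, \emph{Induced representations of reductive $p$-adic groups II}, Ann. Sci. \'Ecole Norm. Sup. 13 (1980).

\end{thebibliography}

\end{document}
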